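\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\DD{{\mathbb D}}
\def\cE{{\mathcal E}}
\def\cK{{\mathcal K}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\tV{{\widetilde V}}
\def\dbar{{\overline\partial}}
\def\eps{{\varepsilon}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\FS}{FS}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Robin formula with error term]
{A Robin formula with a sharp error term}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This note finds the order of the error in Rumely's Robin formula
\begin{equation*}
d_\infty(E) \ = \ e^{-\tV(E)}
\end{equation*}
(\cite{Ru}) when the transfinite diameter is replaced by the diameter of
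order $n$. It also finds the optimal speed at which Fekete points approach
equilibrium.

The first result comes from two convexity theorems of K\"ahler geometry. The
second comes from an additivity property of Toeplitz traces along a Koszul
complex.

\vskip .1 in
We begin with notation. Let $E\subset\CC^N$ be compact and non-pluripolar. Let
$\cP_n$ be the space of polynomials of degree at most $n$, and $q_n$ its
dimension. The Vandermonde determinant $Q_n$ of the monomials in $\cP_n$ has
degree $T_n=\frac{N}{N+1}nq_n$, and
\begin{equation*}
d_n(E) \ = \ \max_{E^{q_n}}|Q_n|^{1/T_n}\ .
\end{equation*}
A maximizing configuration is a {\it Fekete set}. The uniform probability
measure on it is a {\it Fekete measure} $\mu_n$.

Write $G_E$ for the regularized Siciak extremal function, and take
$dd^c=\frac i\pi\partial\dbar$. With
$U_k=\{Z_0=\dots=Z_{k-1}=0,\ Z_k\ne0\}\subset\PP^N$, the iterated Robin
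constant is
\begin{equation*}
\tV(E) \ = \ \frac1N\sum_{k=1}^N\int_{U_k}(G_E-\log|z_k|)\,(dd^cG_E)^{N-k}\ ,
\end{equation*}
where the integrands are extended across the hyperplane at infinity. Rumely's
theorem says that
\begin{equation*}
\eps_n(E) \ := \ \log d_n(E)+\tV(E)
\end{equation*}
tends to $0$. This quantity is invariant under dilations.

Let $B$ be the closed unit ball and $E_\delta$ the closed
$\delta$-neighborhood of $E$. One calls $E$ a {\it Markov set} if
$\|\nabla p\|_E\le An^m\|p\|_E$ for some $A,m$ and all $n\ge1$, $p\in\cP_n$.
By a theorem of Bialas-Ciez and Pierzcha{\l}a (\cite{BP}, Theorem 1.1), this
holds if and only if $G_E\le C\dist(\cdot,E)^\alpha$ for some $C,\alpha>0$.

\begin{theorem}\label{Thm1}
Let $E\subset\CC^N$ be compact and non-pluripolar, and let $n\ge2$.

{\rm(a)} Up to $O(1/n)$, the ball has the smallest error:
\begin{equation*}
\eps_n(E) \ \ge \ \eps_n(B)-\frac{N+1}{2Nn}\ ,\qquad
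\eps_n(B) \ = \ \frac{(N+1)^2}{4N}\,\frac{\log n}{n}+O\Big(\frac1n\Big)\ .
\end{equation*}

{\rm(b)} If $E\subset B$ and $0<\delta\le1$, then, with $C_N$ depending only
on $N$,
\begin{equation*}
\eps_n(E) \ \le \ \sup_{E_\delta}G_E+C_N\,\frac{\log(n/\delta)}{n}\ .
\end{equation*}

{\rm(c)} If $E$ is a Markov set, then $\eps_n(E)$ has exact order $(\log n)/n$
as $n\to\infty$. Moreover, for all Fekete measures and all $v\in C^2(\PP^N)$,
\begin{equation*}
\Big|\int v\,d\mu_n-\int v\,(dd^cG_E)^N\Big|
\ \le \ C_E\,\|v\|_{C^2}\,\frac{\log n}{n}\ .
\end{equation*}
\end{theorem}

The upper estimates in (c) hold on any polarized manifold. Let $X$ be a
connected complex projective manifold of dimension $N$, and $L$ an ample line
bundle on it. We write line bundles and metrics additively, with
$|s|_\phi=|s|e^{-\phi}$, and abbreviate `plurisubharmonic' to `psh'. Fix a
smooth metric $\phi_0$ on $L$ with $\omega_0=dd^c\phi_0>0$. For a bounded psh
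metric $\phi$, put $\MA(\phi)=(dd^c\phi)^N/L^N$ and
\begin{equation*}
\cE(\phi) \ = \ \frac1{(N+1)L^N}\sum_{j=0}^N
   \int_X(\phi-\phi_0)\,(dd^c\phi)^j\wedge\omega_0^{N-j}\ .
\end{equation*}
All $L^2$ norms on $X$ use the measure $\MA(\phi_0)$. Let $S_1,\dots,S_{q_n}$
be a basis of $H^0(X,nL)$ which is orthonormal for the metric $n\phi_0$.

Given a non-pluripolar compact set $E\subset X$ and a continuous metric $\psi$
on $L|_E$, put
\begin{equation*}
\Delta_n(E,\psi) \ = \ \max_{x_1,\dots,x_{q_n}\in E}|\det(S_i(x_j))|_{n\psi}\ .
\end{equation*}
Fekete sets and measures are defined by the maximizers, as before. The
{\it envelope} of $(E,\psi)$ is the supremum of the psh metrics on $L$ which
are at most $\psi$ on $E$. When $L=\cO_{\PP^N}(1)$ we take $\phi_0$ to be the
Fubini--Study metric and regard metrics as functions on $\CC^N$. The setting of
Theorem \ref{Thm1} is then $\psi=0$.

\begin{theorem}\label{Thm2}
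Let $\phi$ be the envelope of $(E,\psi)$. Suppose that
$\|\phi-\phi_0\|_{C^\alpha}\le M$ for some $0<\alpha<1$, and let
$0<\gamma\le2$. There is a constant $C$, depending only on
$X,L,\phi_0,\alpha,M,\gamma$, such that {\rm(a)} and {\rm(b)} hold for
$n\ge C$.

{\rm(a)} \ $\displaystyle
\Big|\frac{\log\Delta_n(E,\psi)}{nq_n}+\cE(\phi)\Big|\le C\,\frac{\log n}{n}$.

{\rm(b)} For every Fekete measure $\mu_n$ and every $v\in C^\gamma(X)$,
\begin{equation*}
\Big|\int v\,d\mu_n-\int v\,\MA(\phi)\Big|
\ \le \ C\,\|v\|_{C^\gamma}\Big(\frac{\log n}{n}\Big)^{\gamma/2}\ .
\end{equation*}

{\rm(c)} The bound in {\rm(b)} is optimal for every $X,L,\gamma$. That is, there
are $\alpha,M,c>0$ such that for each large $n$ one can find $\psi$ on $E=X$
satisfying the hypothesis, a Fekete measure $\mu_n$, and a smooth $v\ne0$, for
which the left side in {\rm(b)} is at least
$c\|v\|_{C^\gamma}((\log n)/n)^{\gamma/2}$.
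\end{theorem}

Part (a) is optimal too: $\Delta_n(X,\phi_0)^2\ge q_n!$, while $\cE(\phi_0)=0$.

\vskip .1 in
Rumely's formula was symmetrized by DeMarco and Rumely (\cite{DR}), and
extended to big line bundles by Berman and Boucksom (\cite{BB}). The convergence
$\mu_n\to\MA(\phi)$ is due to Berman, Boucksom and Witt Nystr\"om (\cite{BBW}).
These results give no rates.

Dinh, Ma and Nguy\^en (\cite{DMN}) obtained rates in all dimensions, under a
regularity hypothesis which implies ours. Their form of Theorem \ref{Thm2}(b)
has the factor $((\log n)^3/n)^{\beta\gamma}$ with $\beta\le1/36$. Vu
(\cite{Vu}) and Ahn and Nguyen (\cite{AN}) treated further classes of sets. For
$N=1$, H\"older weights and sets with $C^2$ boundary, Wu (\cite{Wu}) recently
proved the estimate in (a), and obtained $\sqrt{(\log n)/n}$ in (b) for
$\gamma=2$. Thus (b) improves on his bound even for curves. When $E=X$ and
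$\psi$ is smooth and strictly psh, Lev and Ortega-Cerd\`a (\cite{LO}) found the
exact order $n^{-1/2}$ for $\gamma=1$. By (c), that bound cannot hold uniformly
for H\"older metrics. For $N=1$, lower bounds like Theorem \ref{Thm1}(a) are
classical (\cite{Po}, Chapter 11). Related bounds for product sets are in
\cite{ABL}.

\vskip .1 in
The proofs use the following known facts. A {\it subgeodesic} is a uniformly
bounded family of metrics $\phi_t$, $0\le t\le1$, such that $\phi_{\re t}(x)$ is
psh in $(t,x)$.

\vskip .05 in
(F1) The energy $\cE$ is increasing, its differential at $\phi$ is $\MA(\phi)$,
and $\cE(\phi')-\cE(\phi)\le\int(\phi'-\phi)\MA(\phi)$. It is convex along
subgeodesics. Each bounded psh metric $\phi$ is joined to $\phi_0$ by a
subgeodesic which is Lipschitz in $t$ with constant $\|\phi-\phi_0\|_\infty$,
and along which $\cE$ is affine (\cite{BB}, \cite{BBGZ}, \cite{BF}).

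(F2) Let $\chi_t$ be a subgeodesic of metrics on an ample bundle $F$. Form the
Gram determinant of a fixed basis of $H^0(X,K_X+F)$ for the norm
$\int|s|^2e^{-2\chi_t}$. Its logarithm is concave in $t$ (Berndtsson \cite{Bn};
see \cite{BF} for non-smooth metrics).

(F3) One has $q_n^{-1}\sum|S_i|^2_{n\phi_0}=1+O(1/n)$ in the $C^2$ norm
(\cite{Ze}). On projective space the error term is zero.

(F4) Let $u$ be psh on $\CC^N$, with $u-\log^+|z|$ bounded. Its Robin function
$\rho_u$, the regularization of
$\limsup_{|\lambda|\to\infty}(u(\lambda z)-\log|\lambda|)$, is a bounded psh
metric on $\cO_{\PP^{N-1}}(1)$. For two such functions $u,w$,
\begin{equation*}
\int_{\CC^N}(u\,dd^cw-w\,dd^cu)\wedge(dd^cw)^{N-1}
\ = \ \int_{\PP^{N-1}}(\rho_u-\rho_w)\MA(\rho_w)
\end{equation*}
(Bedford and Taylor \cite{BT}, Theorem 5.5).

(F5) Write $\rho_E=\rho_{G_E}$, let $\cE'$ be the energy on $\PP^{N-1}$, and let
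$\DD$ be the closed unit polydisc. Then (\cite{DR}, \cite{BB})
\begin{equation*}
\tV(E) \ = \ \cE'(\rho_E)-\cE'(\rho_\DD)
\ = \ \frac{N+1}{N}\big(\cE(G_E)-\cE(G_\DD)\big)\ .
\end{equation*}

\vskip .05 in
Below, $C$ denotes constants which may change from line to line. We also use two
elementary remarks. First, if $|s|^2_{n\psi}\le A\|s\|^2$ on $E$ for all
$s\in H^0(X,nL)$ and some Hermitian norm, then Hadamard's inequality gives
\begin{equation}\label{Had}
\Delta_n(E,\psi)^2 \ \le \ A^{q_n}\det(\langle S_i,S_j\rangle)\ .
\end{equation}
Second, for $\phi$ as in Theorem \ref{Thm2}, the local weights $n\phi$ vary by
$O(1)$ on balls of radius $n^{-1/\alpha}$. Let $F$ be a fixed Hermitian line
bundle and $s\in H^0(X,nL+F)$. In a fixed finite set of local frames, the mean
value and Cauchy inequalities give
\begin{equation}\label{MV}
(|s|+|\nabla s|)\,e^{-n\phi} \ \le \ n^C\|s\|_{n\phi}\ .
\end{equation}

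The first lemma is the convexity argument of Zhang (\cite{Zh}) and Donaldson
(\cite{Do}). For a basis $\ell=(\ell_i)$ of $H^0(X,nL)$, put
$\FS(\ell)=\frac1{2n}\log(q_n^{-1}\sum|\ell_i|^2)$.

\begin{lemma}\label{Chow}
Let $\ell_i=\sum_jA_{ij}S_j$ be a basis, and let $e^{a_i}$ be the singular
values of $A$. For large $n$,
\begin{equation*}
\log|\det A| \ \le \ nq_n\big(\cE(\FS(\ell))-\cE(\FS(S))\big)
   +\frac{Cq_n}{n}\max|a_i|\ .
\end{equation*}
On projective space this holds for all $n\ge1$, with $C=0$.
\end{lemma}

\begin{proof}
After unitary changes of both bases, $\ell_i=e^{a_i}S_i$. The metrics
$\FS((e^{ta_i}S_i))$ form a subgeodesic, so by (F1)
\begin{equation*}
n\big(\cE(\FS(\ell))-\cE(\FS(S))\big) \ \ge \
\sum_ia_i\int\frac{|S_i|^2}{\sum_j|S_j|^2}\,\MA(\FS(S))\ .
\end{equation*}
By (F3) each integral equals $q_n^{-1}(1+O(1/n))$. On projective space it equals
$q_n^{-1}$.
\end{proof}

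The second part of the next lemma follows Berman (\cite{Be}) and Berman and
Freixas (\cite{BF}).

\begin{lemma}\label{Bounds}
The following hold for large $n$, and on $\PP^N$ for all $n\ge1$.

{\rm(i)} Under the hypothesis of Theorem \ref{Thm2},
\begin{equation*}
\log\Delta_n(E,\psi) \ \ge \ -nq_n\cE(\phi)-Cq_n\ .
\end{equation*}

{\rm(ii)} For any bounded psh metric $\phi$, with $C$ independent of $\phi$,
\begin{equation*}
\tfrac12\log\det(\langle S_i,S_j\rangle_{n\phi})
\ \le \ -nq_n\cE(\phi)+Cq_n\|\phi-\phi_0\|_\infty\ .
\end{equation*}
\end{lemma}

\begin{proof}
(i) Let $\{x_i\}$ be a Fekete set, and take Lagrange sections $\ell_i$ with
$|\ell_i(x_j)|_{n\psi}=\delta_{ij}$. By maximality, $|\ell_i|_{n\psi}\le1$ on
$E$. Hence $|\ell_i|_{n\phi}\le1$ on $X$. As $\phi\le\psi$ on $E$, it follows
that $\phi(x_i)=\psi(x_i)$, and
\begin{equation}\label{Leb}
\sup_X|s|_{n\phi} \ \le \ q_n\max_i|s(x_i)|_{n\phi}
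\qquad(s\in H^0(X,nL))\ .
\end{equation}
Apply Lemma \ref{Chow}. Here $|\det A|=1/\Delta_n(E,\psi)$, $\FS(\ell)\le\phi$,
and $\FS(S)=\phi_0+O(n^{-2})$. Also $|a_i|\le Cn$, since by (\ref{MV}) the norm
$\|\sum c_i\ell_i\|_{n\phi_0}$ is within a factor $e^{Cn}$ of $\max|c_i|$.

(ii) Choose $c\ge0$ such that $c\phi_0$ and the volume form $\MA(\phi_0)$ induce
a positive metric on $cL-K_X$. On $\PP^N$ take $c=0$. Let $\phi_t$ be the path
from $\phi_0$ to $\phi$ in (F1), and $h$ its right derivative at $t=0$. Then
$|h|\le\|\phi-\phi_0\|_\infty$. Dividing
$t\cE(\phi)=\cE(\phi_t)\le\int(\phi_t-\phi_0)\MA(\phi_0)$ by $t$ gives
$\int h\MA(\phi_0)\ge\cE(\phi)$.

By (F2), the function
$g(t)=\frac12\log\det(\langle S_i,S_j\rangle_{(n-c)\phi_t+c\phi_0})$ is concave.
Since $g(0)=0$,
\begin{equation*}
g(1) \ \le \ g'(0^+) \ = \ -(n-c)\int h\sum_i|S_i|^2_{n\phi_0}\,\MA(\phi_0)\ .
\end{equation*}
Now use (F3), and note that $(n-c)\phi+c\phi_0$ differs from $n\phi$ by at most
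$c\|\phi-\phi_0\|_\infty$.
\end{proof}

\vskip .1 in
We turn to Toeplitz traces. Fix a very ample bundle $H$ and a basis
$e_0,\dots,e_m$ of its sections, and give $H$ the metric with $\sum|e_b|^2=1$.
Trivialize the Hermitian line bundles which occur by Borel sections of unit
length, compatibly with tensor products. Sections then become functions, and
$e=(e_b)$ lifts the embedding $X\subset\PP^m$ to the unit sphere of $\CC^{m+1}$.
Fix a real function $v$ on $X$ with $\|v\|_{C^2}\le1$.

Let $Y$ be a finite disjoint union of copies of $X$, carrying a finite measure.
For a finite-dimensional subspace $W\subset L^2(Y)$ with orthogonal projection
$P$, put
\begin{equation*}
\tau(W) \ = \ \tr(vP)\ .
\end{equation*}
This is additive on orthogonal sums and invariant under complex conjugation,
and $|\tau(W)|\le\dim W$. If $W'$ is a second such subspace, with projection
$P'$, the {\it defect} of the pair is
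\begin{equation*}
\df(W,W') \ = \ \sum_b\|P'e_b-e_bP\|_2^2\ ,
\end{equation*}
where $\|\cdot\|_2$ is the Hilbert--Schmidt norm. Expanding the square gives
\begin{equation}\label{D1}
\begin{split}
\df(W,W') \ &= \ \dim W'-\dim W+2\sum_b\|(1-P')e_bP\|_2^2\\
&= \ \dim W-\dim W'+2\sum_b\|(1-P)\overline{e_b}P'\|_2^2\ .
\end{split}
\end{equation}
So the defect is at least $|\dim W'-\dim W|$. Equality holds if $e_bW\subset W'$
for all $b$, or if $\overline{e_b}W'\subset W$ for all $b$. The defect also
bounds $\sum_b\|(1-P')e_bP\|_2^2$.

Put $\lambda(x,y)=\sum e_b(x)\overline{e_b(y)}$ and
$\kappa=(1-|\lambda|^2)^{1/2}$. Then $e(x)-\lambda e(y)$ is orthogonal to $e(y)$
and has length $\kappa$. In terms of integral kernels, this gives
\begin{equation}\label{D2}
\df(W,W') \ = \ \iint\big(|P'(x,y)-\lambda P(x,y)|^2+\kappa^2|P(x,y)|^2\big)\ .
\end{equation}
Off-diagonal estimates of this kind occur in \cite{BH} and \cite{Fi}. We use
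them to show that $\tau$ is almost additive on exact sequences which are not
orthogonal.

\begin{lemma}\label{Trace}
For $i=1,2$, let $(W_i,W_i')$ be a pair in $L^2(Y_i)$ of defect at most $r$,
where $r\ge1$. Let $\Phi:W_1\to W_2$ and $\Phi':W_1'\to W_2'$ be linear maps
with
\begin{equation*}
\Phi'P_1'e_b \ = \ P_2'e_b\Phi\quad\text{on $W_1$, for all $b$.}
\end{equation*}
Suppose that $R\ge\max(2,\dim W_1)$, and that the nonzero singular values of
$\Phi$ lie in $[1/R,R]$. Then
\begin{equation*}
|\tau(W_1)-\tau(\ker\Phi)-\tau(\im\Phi)| \ \le \ Cr\log R\ ,
\end{equation*}
where $C$ depends only on the embedding of $X$.
\end{lemma}

\begin{proof}
Work on $Y_1\sqcup Y_2$. Let $\chi$ be the indicator function of $Y_2$, and put
$P=P_1\oplus P_2$, $P'=P_1'\oplus P_2'$. For real $t$, let $\Pi$ and $\Pi'$ be
the projections onto the graphs of $e^t\Phi$ and $e^t\Phi'$.

By the singular value decomposition, at $t=-2\log R$ the operator $\Pi$ is
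within $2$ in trace norm of the projection onto $W_1$. At $t=2\log R$ it is
within $2$ of the projection onto $\ker\Phi\oplus\im\Phi$. So it suffices to
show that $\frac d{dt}\tr(v\Pi)=O(r)$.

The first graph is $e^{t\chi}$ times a fixed space. Hence
$\dot\Pi=(1-\Pi)\chi\Pi+\Pi\chi(1-\Pi)$, and
\begin{equation}\label{Der}
\frac d{dt}\tr(v\Pi) \ = \ 2\iint\chi(x)\,(v(x)-v(y))\,|\Pi(x,y)|^2\ .
\end{equation}
By hypothesis, $P'e_b$ maps the first graph into the second, so
\begin{equation}\label{Gr}
(1-\Pi')e_b\Pi \ = \ (1-P')e_b\Pi\ .
\end{equation}
By (\ref{D1}), the pair of graphs therefore has defect at most $5r$.

Extend $v$ to $\PP^m$ with bounded $C^2$ norm, and lift it to
$\CC^{m+1}\setminus\{0\}$. Put
\begin{equation*}
g_b(x)=\frac{\partial v}{\partial Z_b}(e(x))\ ,\qquad
\zeta(x,y)=\sum_bg_b(x)e_b(y)\ .
\end{equation*}
Euler's identity gives $\sum g_be_b=0$. Apply Taylor's formula at $e(x)$ to the
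point $\lambda e(y)$, and recall that the derivatives of $v$ are homogeneous of
degree $-1$. This gives
\begin{gather*}
v(y)-v(x)=2\re(\lambda\zeta)+O(\kappa^2)\ ,\\
\zeta=O(\kappa)\ ,\qquad g_b(y)-\lambda g_b(x)=O(\kappa)\ .
\end{gather*}
(These estimates are trivial for $\kappa\ge1/2$.)

Insert this in (\ref{Der}). By (\ref{D2}), the term $O(\kappa^2)$ contributes
$O(r)$. By (\ref{D2}) and Cauchy--Schwarz, replacing $\lambda\Pi(x,y)$ by
$\Pi'(x,y)$ in the main term also costs $O(r)$. It remains to bound
\begin{align*}
\iint\chi(x)\zeta(x,y)\Pi'(x,y)\Pi(y,x)
\ &= \ \sum_b\tr(\chi g_b\Pi'e_b\Pi)\\
&= \ -\sum_b\tr\big(\Pi\chi\cdot Pg_b(1-P')\cdot(1-P')e_b\Pi\big)\ .
\end{align*}
The last equality uses $\sum g_be_b=0$, (\ref{Gr}), and $\Pi\chi=\Pi\chi P$.

We have $\|(1-P')e_b\Pi\|_2\le C\sqrt r$. Also
$Pg_b(1-P')=(Pg_b-g_bP')(1-P')$, and $Pg_b-g_bP'$ has kernel
\begin{equation*}
P(x,y)\big(g_b(y)-\lambda g_b(x)\big)-g_b(x)\big(P'(x,y)-\lambda P(x,y)\big)\ .
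\end{equation*}
Its Hilbert--Schmidt norm is at most $C\sqrt r$, by (\ref{D2}). So each trace is
$O(r)$.
\end{proof}

\vskip .1 in
\noindent{\bf Proof of Theorem \ref{Thm1}.}
(a) Let $\mu=(dd^cG_E)^N$, a probability measure on $E$ which does not charge
hypersurfaces. Let $\nu$ be the invariant probability measure on $\partial B$.
Write $\Gamma_n(\mu)$ and $\Gamma_n(\nu)$ for the Gram determinants of the
monomials in $\cP_n$, and put $h_j=q_j-q_{j-1}$, $h_0=1$.

Fix $j\ge1$. Let $p_1,\dots,p_{h_j}$ be an orthonormal basis of
$\cP_j\ominus\cP_{j-1}$ in $L^2(\mu)$. Their leading homogeneous parts form a
basis $\hat p$ of $H^0(\PP^{N-1},\cO(j))$. Let $A_j$ be its matrix in a
$\nu$-orthonormal basis. Homogeneous polynomials of different degrees are
$\nu$-orthogonal, so
\begin{equation*}
\Gamma_n(\mu) \ = \ \Gamma_n(\nu)\prod_{j=1}^n|\det A_j|^{-2}\ .
\end{equation*}

Put $u=\frac1{2j}\log(h_j^{-1}\sum|p_i|^2)$. Then $\rho_u=\FS(\hat p)$, and
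$\int u\,d\mu\le0$ by Jensen's inequality. The $\hat p_i$ have no common zero
except the origin, so (F4) applies to $\max(u,-t)$ and $w=G_E$. Using $G_E\ge0$
and letting $t\to\infty$, we find
\begin{equation*}
0 \ \ge \ \int u\,d\mu \ \ge \ \int(\rho_u-\rho_E)\MA(\rho_E)
\ \ge \ \cE'(\rho_u)-\cE'(\rho_E)\ .
\end{equation*}
Now apply Lemma \ref{Chow} on $\PP^{N-1}$, where $\FS(S)=\log|z|=\rho_B$. (For
$N=1$ the lemma is a trivial identity.) With (F5), it gives
\begin{equation*}
\log|\det A_j| \ \le \ jh_j\big(\tV(E)-\tV(B)\big)\ .
\end{equation*}
Since $\sum_{j\le n}jh_j=T_n$, we obtain
\begin{equation}\label{Gram}
\Gamma_n(\mu)\,e^{2T_n\tV(E)} \ \ge \ \Gamma_n(\nu)\,e^{2T_n\tV(B)}\ .
\end{equation}

Integrating $|Q_n|^2$ shows that $d_n(E)^{2T_n}\ge q_n!\,\Gamma_n(\mu)$. The
squared moduli of a $\nu$-orthonormal basis of $\cP_n$ add up to
$\sum_{j\le n}h_j|z|^{2j}$, which is at most $q_n$ on $B$. So by Hadamard's
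inequality
\begin{equation}\label{Ball}
q_n!\,\Gamma_n(\nu) \ \le \ d_n(B)^{2T_n} \ \le \ q_n^{q_n}\,\Gamma_n(\nu)\ .
\end{equation}
As $q_n!\ge(q_n/e)^{q_n}$ and $q_n/2T_n=(N+1)/2Nn$, the first assertion follows.

For a multi-index $k$ with $|k|=j\ge1$, one has
$\int|z^k|^2d\nu=k!/(j!\,h_j)$. With $x=k/j$, Stirling's formula gives
\begin{equation*}
\log\frac{k!}{j!} \ = \ j\sum_ix_i\log x_i+\frac12\sum_i\log(k_i+1)
   -\frac12\log j+O(1)\ .
\end{equation*}
Average over $|k|=j$. The mean of $\log(k_i+1)$ is $\log j+O(1)$. The
distribution function of $x_i$ is uniformly within $O(1/j)$ of its limit, and
$x\log x$ has bounded variation on $[0,1]$. So the mean of $x_i\log x_i$ is a
constant plus $O(1/j)$. Since $\log h_j=(N-1)\log j+O(1)$, summing over $j$ gives
\begin{equation*}
\log\Gamma_n(\nu) \ = \ -cT_n-\tfrac{N-1}{2}\,q_n\log n+O(q_n)
\end{equation*}
for some constant $c$. By (\ref{Ball}),
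\begin{equation*}
2T_n\log d_n(B) \ = \ -cT_n+\tfrac{N+1}{2}\,q_n\log n+O(q_n)\ .
\end{equation*}
The Robin formula forces $c=2\tV(B)$, and the second assertion follows.

\vskip .05 in
(b) Put $\phi=G_{E_\delta}$. For $a\in E$,
\begin{equation*}
\log^+(|z|/2) \ \le \ \phi(z) \ \le \ \log^+(|z-a|/\delta)\ ,
\end{equation*}
so $\|\phi-\phi_0\|_\infty\le\log(1/\delta)+C$. Since $\phi$ vanishes on the open
$\delta$-neighborhood of $E$, each $p\in\cP_n$ satisfies
$|p|^2\le C\delta^{-2N}\|p\|^2_{n\phi}$ on $E$. By (\ref{Had}) and Lemma
\ref{Bounds},
\begin{align*}
\log\Delta_n(E,0) \ &\le \ -nq_n\cE(G_{E_\delta})+Cq_n\log(2/\delta)\ ,\\
\log\Delta_n(\DD,0) \ &\ge \ -nq_n\cE(G_\DD)-Cq_n\ .
\end{align*}
The ratio of these two maxima is $(d_n(E)/d_n(\DD))^{T_n}$. By Hadamard's
inequality, $d_n(\DD)^{2T_n}\le q_n^{q_n}$. So (F5) gives
\begin{equation*}
\log d_n(E) \ \le \ -\tV(E_\delta)+C_N\frac{\log(n/\delta)}{n}\ .
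\end{equation*}
Finally, $G_E\le G_{E_\delta}+\sup_{E_\delta}G_E$. By the first formula in (F5),
this gives $\tV(E)\le\tV(E_\delta)+\sup_{E_\delta}G_E$.

\vskip .05 in
(c) Dilate $E$ into $B$, and take $\delta=n^{-1/\alpha}$ in (b). With (a), this
gives the order of $\eps_n(E)$.

The last assertion is a case of Theorem \ref{Thm2}(b), once we know that $G_E$
is a H\"older metric on all of $\PP^N$. Let $\hat G$ be the log-homogeneous psh
function on $\CC^{N+1}$ with $\hat G(1,z)=G_E(z)$. Let $g$ be a unitary matrix
at small distance $\delta$ from the identity. Then $\hat G(g(1,z))$ is psh of
logarithmic growth in $z$, and is at most $C\delta^\alpha$ on $E$. Hence
$\hat G\circ g\le\hat G+C\delta^\alpha$, as required. \hfill$\Box$

\vskip .1 in
\noindent{\bf Proof of Theorem \ref{Thm2}.}
Part (a) follows from Lemma \ref{Bounds}, (\ref{Had}) and (\ref{MV}).

For (b), it is enough to treat $\gamma=2$. Indeed, smoothing $v\in C^\gamma$ at
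scale $\delta=\sqrt{(\log n)/n}$ changes it by $O(\delta^\gamma)$, and gives a
function of $C^2$ norm $O(\delta^{\gamma-2})$. So let $v$ be real, with
$\|v\|_{C^2}\le1$. Let $k$ be a large integer, and write
\begin{equation*}
a\approx b\qquad\text{for}\qquad|a-b|\le Ck^{N-1}\log k\ .
\end{equation*}

Give $dL$ the metric $d\phi$, and put $\tau_d=\tau(H^0(X,dL))$. For a fixed
Hermitian bundle $F$, pair $W=H^0(X,dL+F)$ with $W'=H^0(X,dL+F+H)$. If
$k\le|d|\le Ck$, this pair has defect $O(k^{N-1})$, by (\ref{D1}) and
Riemann--Roch. Both spaces vanish if $d<0$.

\vskip .05 in
{\it Step 1: two comparisons.} Apply Lemma \ref{Trace} to the evaluation map
from $H^0(X,kL)$ to $\ell^2$ of a Fekete set. The target, paired with itself,
has defect $0$. By (\ref{MV}) and (\ref{Leb}), the map is bijective with
singular values in $[k^{-C},k^C]$. Hence
\begin{equation}\label{C1}
q_k\int v\,d\mu_k \ \approx \ \tau_k\ .
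\end{equation}

Next, for fixed $F$ and $k\le d\le Ck$,
\begin{equation}\label{C2}
\tau(H^0(X,dL+F)) \ \approx \ \tau_d\ .
\end{equation}
To see this, choose $F_1$ such that $F_1$ and $F_1-F$ have nonzero sections.
Multiplication by such a section $\theta$ embeds $H^0(X,dL)$, respectively
$H^0(X,dL+F)$, in $H^0(X,dL+F_1)$ with codimension $O(k^{N-1})$. The set
$\{|\theta|<\eta\}$ has volume $O(\eta^c)$ for some $c>0$. By (\ref{MV}), for
$\eta=k^{-C}$ it carries at most half the $L^2$ mass of any section. So the
singular values lie in $[k^{-C},k^C]$, and Lemma \ref{Trace} gives (\ref{C2}).
In particular, $\tau_{d+1}\approx\tau_d$.

\vskip .05 in
{\it Step 2: sections adapted to $\phi$.} There is a tuple
$s=(s_0,\dots,s_N)$ of sections of $2kL$ with
\begin{equation}\label{Sec}
k^{-C} \ \le \ |s|_{2k\phi} \ \le \ k^C\qquad\text{on $X$.}
\end{equation}
Indeed, let $(f_j)$ be an orthonormal basis of $H^0(X,2kL)$. The
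Ohsawa--Takegoshi theorem for extension from a point (see \cite{De}) gives
$\sum|f_j|^2_{2k\phi}\ge1/C$. Let each $s_i$ be a combination of the $f_j$, all
coefficients being independent standard complex Gaussians.

With probability at least $1/2$ we have $\|s\|\le k^C$. In that case (\ref{MV})
gives the upper bound. It also gives a constant $C_1$ such that, for $0<\eta<1$,
the inequality $|s(x)|_{2k\phi}\le\eta$ implies $|s(y)|_{2k\phi}\le C\eta$
whenever $\dist(x,y)\le\eta k^{-C_1}$. At a fixed $y$, the latter event has
probability $O(\eta^{2N+2})$. A net of mesh $\eta k^{-C_1}$ has
$O((k^{C_1}/\eta)^{2N})$ points. Taking $\eta$ to be a large negative power of
$k$ proves (\ref{Sec}).

\vskip .05 in
{\it Step 3: the $\dbar$-equation.} Let $F$ be trivial or $K_X$, and let
$k\le|l|\le Ck$. Let $\xi$ be a smooth $\dbar$-closed $(0,q)$-form with values
in $lL+F$, where $1\le q\le N$. Then there are smooth $w,\eta$ with
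\begin{equation}\label{Hodge}
\xi \ = \ \dbar w+\eta\ ,\qquad\|w\|\le C\|\xi\|\ .
\end{equation}
Here $\eta=0$ if $q<N$ or if $\xi$ is exact. If $q=N$, then $\|\eta\|$ is at most
$C$ times the norm of the functional $g\mapsto\int g\xi$ on $H^0(X,K_X-lL-F)$.

To prove this, fix a large constant $c_0$, and apply Richberg's theorem
(\cite{Ri}) to $(1-2c_0/k)\phi+(2c_0/k)\phi_0$. We obtain a smooth metric
$\phi'=\phi+O(1/k)$ with $dd^c\phi'\ge(c_0/k)\omega_0$. The norms defined by
$l\phi'$ and $l\phi$ are uniformly equivalent.

Use $l\phi'$ to define the $\dbar$-Laplacian. By the Bochner--Kodaira--Nakano
inequality (\cite{De}), it is at least $1$ on $(0,q)$-forms if $l>0$ and
$q\ge1$. By Serre duality the same holds if $l<0$ and $q\le N-1$. Its nonzero
eigenvalues in degree $N$ also occur in degree $N-1$. So (\ref{Hodge}) is the
Hodge decomposition, and the bound for the harmonic part $\eta$ is Serre
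duality.

\vskip .05 in
{\it Step 4: the Koszul complex.} Let $d$ be an odd multiple of $k$ with
$|d|\le Ck$, and put $d^*=2(N+1)k-d$. Consider the complexes
\begin{align*}
\cK_i \ &= \ H^0(X,(d-2ik)L)\otimes\Lambda^i\CC^{N+1}\ ,\\
\cK_i^* \ &= \ H^0(X,K_X+(d^*-2ik)L)\otimes\Lambda^i\CC^{N+1}\ ,
\end{align*}
whose differential $\iota$ is contraction with $s$. Put $I=\iota\cK_1$ and
$I^*=\iota\cK_1^*$.

We use Andersson's formalism (\cite{An}). On $(0,*)$-forms with values in the
exterior algebra, $\iota$ and $\dbar$ act as anticommuting antiderivations. Put
$\nabla=\iota-\dbar$. Let $\sigma=\overline s/|s|^2$, a smooth section of
$(-2kL)\otimes\CC^{N+1}$ with $\iota\sigma=1$. Then
\begin{equation*}
U \ = \ \sum_{q=0}^NU_q\ ,\qquad U_q \ = \ \sigma\wedge(\dbar\sigma)^q\ ,
\end{equation*}
satisfies $\nabla U=1$. By (\ref{MV}) and (\ref{Sec}), $|U|\le k^C$.

Regard $U_N$ as a $(0,N)$-form with values in $-2(N+1)kL$. Define a pairing
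$\beta$, and a linear map $\Phi$ from $\cK_0$ to the complex conjugate of
$\cK_0^*$, by
\begin{equation*}
\langle\Phi f,\overline g\rangle \ = \ \beta(f,g) \ = \ \int_Xfg\,U_N
\qquad(f\in\cK_0,\ g\in\cK_0^*)\ .
\end{equation*}

{\it We claim that both complexes are exact in degrees $i\ge1$, that the left
and right kernels of $\beta$ are $I$ and $I^*$, and that the nonzero singular
values of $\iota$ and $\Phi$ lie in $[k^{-C},k^C]$.}

The upper bounds are clear. The components $\pm s_jU_N$ of
$\iota U_N=\dbar U_{N-1}$ are exact, so $I$ and $I^*$ lie in the kernels of
$\beta$. We prove the rest for $\cK$; the argument for $\cK^*$ is the same. Let
$f\in\cK_i$ with $\iota f=0$, which is no condition if $i=0$. Then $u=U\wedge f$
satisfies $\nabla u=f$ and $\|u\|\le k^C\|f\|$. Write $u_q$ for its component of
type $(0,q)$. All the bundles which occur are as in Step 3, because $d$ is an
odd multiple of $k$.

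Suppose $i\ge1$. Then $u_N=0$. If $u_q$ is the last nonzero component and
$q\ge1$, then $\dbar u_q=\iota u_{q+1}=0$. Write $u_q=\dbar w$, and replace $u$
by $u+\nabla w$; this removes $u_q$ and preserves $\nabla u=f$. After at most
$N-1$ such steps, $u=u_0$ is holomorphic, $\iota u_0=f$, and
$\|u_0\|\le k^C\|f\|$.

Suppose $i=0$. By Step 3, $u_N=\dbar w+\eta_N$ with $\|\eta_N\|\le C\|\Phi f\|$.
Replace $u$ by $u+\nabla w$. Then $\iota\eta_N=\dbar u_{N-1}$ is exact. So we can
solve $\dbar\eta_{q-1}=\iota\eta_q$ successively for $q=N,\dots,1$, the right
side being closed at each stage. The section $f'=\iota\eta_0$ is holomorphic, and
\begin{equation*}
\|f'\|\le k^C\|\Phi f\|\ ,\qquad\nabla\Big(u-\sum_q\eta_q\Big)=f-f'\ .
\end{equation*}
The form $u-\sum\eta_q$ has no component of type $(0,N)$. So the preceding
descent gives $f-f'=\iota u_0$, with $u_0$ holomorphic and
$\|u_0\|\le k^C\|f\|$. Thus $\dist(f,I)\le k^C\|\Phi f\|$, and each $f\in I$ has
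a preimage of norm at most $k^C\|f\|$. This proves the claim.

\vskip .05 in
Lemma \ref{Trace} applies to each map $\iota$, since $\iota$ commutes with
multiplication by $e_b$. It also applies to $\Phi$. For this, take
\begin{equation*}
W_2 \ = \ \overline{\cK_0^*}\ ,\qquad
W_2' \ = \ \overline{H^0(X,K_X+d^*L-H)}\ .
\end{equation*}
Since $\overline{e_b}W_2'\subset W_2$, the defect is $O(k^{N-1})$. Define $\Phi'$
on $H^0(X,dL+H)$ by the same integral as $\Phi$. The hypothesis of the lemma is
then the identity $\int(e_bf)g\,U_N=\int f(e_bg)\,U_N$. The image of $\Phi$ is
the conjugate of $\cK_0^*\ominus I^*$. We conclude that
\begin{equation}\label{Kos}
\sum_i(-1)^i\tau(\cK_i) \ \approx \ \tau(\cK_0)-\tau(I)
\ \approx \ \tau(\cK_0^*)-\tau(I^*) \ \approx \ \sum_i(-1)^i\tau(\cK_i^*)\ .
\end{equation}

\vskip .05 in
{\it Step 5: the traces are almost polynomial in the degree.} For odd $j>0$, put
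$t_j=\tau_{jk}$ and $t_{-j}=(-1)^Nt_j$. Take $d=jk$ in (\ref{Kos}), use
(\ref{C2}) to remove $K_X$, and replace $i$ by $N+1-i$ on the right. This gives
\begin{equation}\label{Diff}
\sum_{i=0}^{N+1}(-1)^i\binom{N+1}{i}\,t_{j-2i} \ \approx \ 0
\end{equation}
for all odd $j$, positive or negative, in any fixed bounded range.

Let $p_k(x)=\sum_{i=0}^Nb_i(k)x^i$ be the polynomial with $p_k(j)=t_j$ for
$j=1,3,\dots,2N+1$. By (\ref{Diff}), $p_k(j)\approx t_j$ for all odd $j$ in any
fixed bounded range. In particular $p_k(-j)\approx(-1)^Np_k(j)$ at these $N+1$
nodes, and so
\begin{equation*}
b_{N-1}(k) \ \approx \ 0\ .
\end{equation*}
If $k'\in\{3k,3k+1,3k+2\}$, then by (\ref{C2}) we have
$p_{k'}(j)=\tau_{jk'}\approx\tau_{3jk}\approx p_k(3j)$ at the same nodes. Hence
\begin{equation*}
b_i(k') \ \approx \ 3^i\,b_i(k)\qquad(0\le i\le N)\ .
\end{equation*}
For $i\le N-2$ we have $3^i<3^{N-1}$, so induction on $k$ gives
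$b_i(k)\approx0$. (For bounded $k$ the coefficients are bounded, since
$|\tau_d|\le q_d$.) It follows that $\tau_k=p_k(1)\approx b_N(k)$, and therefore
\begin{equation*}
\Big|\frac{\tau_{3k}}{(3k)^N}-\frac{\tau_k}{k^N}\Big|
\ \le \ C\,\frac{\log k}{k}\ .
\end{equation*}

Sum this over $k=n,3n,9n,\dots$. We find that $\tau_n/n^N$ is within
$C(\log n)/n$ of the limit of $\tau_k/k^N$ along this sequence. By (\ref{C1})
and the convergence $\mu_k\to\MA(\phi)$ (\cite{BBW}), that limit is
$\frac{L^N}{N!}\int v\MA(\phi)$. Since $q_n=L^Nn^N/N!+O(n^{N-1})$, another use
of (\ref{C1}) proves (b).

\vskip .1 in
It remains to prove (c). We take the Fekete set of a slightly oscillating
metric, and then remove the oscillation except at the Fekete points themselves.

Let $\delta=a\sqrt{(\log n)/n}$, with $a$ a constant to be chosen. In a
coordinate chart put $v=\chi\cos(\re z_1/\delta)$, where $0\le\chi\le1$ is a
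fixed nonzero cutoff function. Then $\|v\|_{C^\gamma}\le C\delta^{-\gamma}$. For
a small fixed $\eta>0$, the metric
\begin{equation*}
\phi_1 \ = \ \phi_0+\eta\delta^2(v-1) \ \le \ \phi_0
\end{equation*}
has $\|\phi_1-\phi_0\|_{C^2}\le1$ and $dd^c\phi_1\ge\omega_0/2$. Integration by
parts gives, for large $n$,
\begin{equation*}
\int v\,\big(\MA(\phi_0)-\MA(\phi_1)\big)
\ \ge \ \frac{\eta\delta^2}{L^N}\int dv\wedge d^cv\wedge\omega_0^{N-1}
\ \ge \ c_1 \ > \ 0\ .
\end{equation*}
Let $\{x_i\}$ be a Fekete set of order $n$ for $(X,\phi_1)$, with measure
$\mu_n$. By (b), $|\int v\,d\mu_n-\int v\MA(\phi_1)|\le C/a^2$. Neither $c_1$
nor $C$ depends on $a$, so we can fix $a$ with $C/a^2\le c_1/4$.

On a ball of radius $n^{-1/2}$, the local weight $n\phi_1$ is within $O(1)$ of a
pluriharmonic function. The Lagrange sections have norm at most $1$, so
Schwarz's lemma shows that the $x_i$ are separated by a constant times
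$n^{-1/2}$. Choose disjoint coordinate balls $\{|z^{(i)}|<r\}$ centered at the
$x_i$, with $r=c_2n^{-1/2}$ and coordinates translated from a fixed finite
atlas. Let $\chi_1\ge0$ be smooth, supported in $[0,1)$, and equal to $1$ on
$[0,1/2]$. For a small fixed $\eta'>0$, the metric
\begin{equation*}
w \ = \ \phi_0+\frac{\eta'}{n}\sum_i
   \chi_1\big(|z^{(i)}|/r\big)\log\big(|z^{(i)}|/r\big)
\end{equation*}
is psh. Put $\psi=\max(\phi_1,w)$. It is psh, and so is its own envelope.

We have $\psi=\phi_0$ near the complement of the balls. For a large constant $b$,
we have $\psi=\phi_1$ wherever $|z^{(i)}|\le n^{-b}$. Thus $\psi-\phi_0$ is
$O((\log n)/n)$ and has Lipschitz constant $O(n^{b-1})$. It is therefore bounded
in $C^\alpha$, uniformly in $n$, for any $\alpha<1/b$.

Since $\psi\ge\phi_1$, with equality at the $x_i$, the set $\{x_i\}$ is also a
Fekete set for $(X,\psi)$. The measures $\MA(\psi)$ and $\MA(\phi_0)$ agree off
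the balls, and have the same mass on each ball by Stokes' theorem. So their
integrals against $v$ differ by $O(r/\delta)$, which tends to $0$. For large $n$
it follows that
\begin{equation*}
\Big|\int v\,d\mu_n-\int v\,\MA(\psi)\Big| \ \ge \ \frac{c_1}{2}
\ \ge \ c\,\|v\|_{C^\gamma}\Big(\frac{\log n}{n}\Big)^{\gamma/2}\ .
\end{equation*}
This proves (c). \hfill$\Box$

\vskip .1 in
\noindent{\bf Generalizations.}
The proof of Theorem \ref{Thm2}(b) shows that the same estimate holds for the
normalized Bergman measures of $n\phi$, whose value on $v$ is $\tau_n/q_n$. Step
1 then extends it to any array of $q_n$ interpolation nodes in $E$ whose Lebesgue
constants grow polynomially. Indeed, (\ref{Leb}) is needed there only with $n^C$
in place of $q_n$.

Theorem \ref{Thm1}(c) cannot be extended to all non-pluripolar sets, whatever
the rate. Given positive numbers $\eta_n\to0$, let $E$ be the union of $B$ with a
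Fekete set of order $n$ for $(1+\eta_n)B$, for each $n$. Then $E$ is compact, and
$G_E=G_B$ because countable sets are pluripolar. Hence
$\eps_n(E)\ge\log(1+\eta_n)+\eps_n(B)$, and this tends to $0$ as slowly as one
likes.

Two points are left open. The metric in Theorem \ref{Thm2}(c) depends on $n$, so
it is the uniform estimate which is shown to be optimal. And for a general Markov
set we have not determined the limit points of $n\,\eps_n(E)/\log n$, beyond
showing that they are finite and at least $(N+1)^2/4N$.

\begin{thebibliography}{BBGZ}

\bibitem[AN]{AN} H. Ahn and N. C. Nguyen, {\it Convergence speed for Fekete
points on uniformly polynomially cuspidal sets}, arXiv:2408.03053.

\bibitem[ABL]{ABL} G. Alpan, T. Bayraktar and N. Levenberg, {\it Widom factors
in $\CC^n$}, arXiv:2504.17727.

\bibitem[An]{An} M. Andersson, {\it Residue currents and ideals of holomorphic
functions}, Bull. Sci. Math. 128 (2004), 481--512.

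\bibitem[BH]{BH} R. Bardenet and A. Hardy, {\it Monte Carlo with determinantal
point processes}, Ann. Appl. Probab. 30 (2020), 368--417.

\bibitem[BT]{BT} E. Bedford and B. A. Taylor, {\it Plurisubharmonic functions
with logarithmic singularities}, Ann. Inst. Fourier 38 (1988), 133--171.

\bibitem[Be]{Be} R. Berman, {\it Analytic torsion, vortices and positive Ricci
curvature}, arXiv:1006.2988.

\bibitem[BB]{BB} R. Berman and S. Boucksom, {\it Growth of balls of holomorphic
sections and energy at equilibrium}, Invent. Math. 181 (2010), 337--394.

\bibitem[BBGZ]{BBGZ} R. Berman, S. Boucksom, V. Guedj and A. Zeriahi, {\it A
variational approach to complex Monge--Amp\`ere equations}, Publ. Math. IH\'ES
117 (2013), 179--245.

\bibitem[BBW]{BBW} R. Berman, S. Boucksom and D. Witt Nystr\"om, {\it Fekete
points and convergence towards equilibrium measures on complex manifolds}, Acta
Math. 207 (2011), 1--27.

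\bibitem[BF]{BF} R. Berman and G. Freixas i Montplet, {\it An arithmetic
Hilbert--Samuel theorem for singular hermitian line bundles and cusp forms},
Compos. Math. 150 (2014), 1703--1728.

\bibitem[Bn]{Bn} B. Berndtsson, {\it Curvature of vector bundles associated to
holomorphic fibrations}, Ann. of Math. 169 (2009), 531--560.

\bibitem[BP]{BP} L. Bialas-Ciez and R. Pierzcha{\l}a, {\it H\"older continuity
of Green functions for Markov sets}, arXiv:2611.33131.

\bibitem[De]{De} J.-P. Demailly, {\it Analytic Methods in Algebraic Geometry},
International Press, 2012.

\bibitem[DR]{DR} L. DeMarco and R. Rumely, {\it Transfinite diameter and the
resultant}, J. Reine Angew. Math. 611 (2007), 145--161.

\bibitem[DMN]{DMN} T.-C. Dinh, X. Ma and V.-A. Nguy\^en, {\it Equidistribution
speed for Fekete points associated with an ample line bundle}, Ann. Sci. \'Ec.
Norm. Sup\'er. 50 (2017), 545--578.

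\bibitem[Do]{Do} S. K. Donaldson, {\it Scalar curvature and projective
embeddings, II}, Q. J. Math. 56 (2005), 345--356.

\bibitem[Fi]{Fi} S. Finski, {\it On the localization of the Bergman kernel and
applications to Toeplitz theory}, arXiv:2508.03416.

\bibitem[LO]{LO} N. Lev and J. Ortega-Cerd\`a, {\it Equidistribution estimates
for Fekete points on complex manifolds}, J. Eur. Math. Soc. 18 (2016), 425--464.

\bibitem[Po]{Po} Ch. Pommerenke, {\it Univalent Functions}, Vandenhoeck \&
Ruprecht, 1975.

\bibitem[Ri]{Ri} R. Richberg, {\it Stetige streng pseudokonvexe Funktionen},
Math. Ann. 175 (1968), 257--286.

\bibitem[Ru]{Ru} R. Rumely, {\it A Robin formula for the Fekete--Leja
transfinite diameter}, Math. Ann. 337 (2007), 729--738.

\bibitem[Vu]{Vu} D.-V. Vu, {\it Equidistribution rate for Fekete points on some
real manifolds}, arXiv:1512.08262.

\bibitem[Wu]{Wu} H. Wu, {\it Growth rate of balls of holomorphic sections on
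compact Riemann surfaces}, arXiv:2604.12333.

\bibitem[Ze]{Ze} S. Zelditch, {\it Szeg\H{o} kernels and a theorem of Tian},
Internat. Math. Res. Notices 1998, 317--331.

\bibitem[Zh]{Zh} S. Zhang, {\it Heights and reductions of semi-stable
varieties}, Compositio Math. 104 (1996), 77--105.

\end{thebibliography}

\end{document}
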